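# Knotted minimal surfaces in the round four-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lawson proved that closed embedded minimal surfaces in the round three-sphere are unknotted. We show that in the round four-sphere minimality imposes no restriction on the knot group. For every closed surface $F\subset S^4$ there are closed embedded minimal surfaces whose complements have the same fundamental group as $S^4\setminus F$. Moreover, every orientable ribbon surface-link is isotopic to a minimal surface after trivial handles are added.

## 1. Introduction

A closed embedded minimal surface in the round $S^3$ is connected (Frankel [F]) and unknotted (Lawson [L]). See [CF] for recent extensions in codimension one. Can a minimal surface in the round $S^4$ be knotted, and if so, which groups occur?

The strongest existence results in $S^4$ concern intrinsic properties. Karpukhin, Kusner, McGrath and Stern [KKMS] minimally embed every closed nonorientable surface, as a doubling of a great sphere. Caniato [C] constructs negatively curved doublings of the Clifford torus, which bound handlebodies and so are unknotted. To my knowledge, no connected closed embedded minimal surface in the round $S^4$ was known to be knotted. We determine exactly which groups occur.

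**Theorem 1.** Let $F\subset S^4$ be a smoothly embedded closed surface, not necessarily connected or orientable. There are closed embedded minimal surfaces $\Sigma_j$ in the round $S^4$, with bounded area and $\chi(\Sigma_j)\to-\infty$, such that
$$\pi_1(S^4\setminus\Sigma_j)\cong\pi_1(S^4\setminus F).$$

By Alexander duality, $\Sigma_j$ and $F$ have the same numbers of orientable and of nonorientable components. In particular, every 2-knot group, and hence every classical knot group, is the group of a connected orientable minimal surface.

A *ribbon surface-link* is obtained from a trivial link of 2-spheres by surgery along 1-handles. Spun knots are examples. Adding a *trivial handle* means taking the connected sum with an unknotted torus.

**Theorem 2.** If $F$ is an orientable ribbon surface-link, then $\Sigma_j$ can be chosen isotopic to $F$ with trivial handles added.

We do not prescribe the genus. In particular, we make no claim about knotted minimal spheres or tori.

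**Method.** Kapouleas and Yang [KY] double the Clifford torus inside $S^3$. Caniato's idea is to double it in the direction normal to $S^3$. We do both at once, which produces four sheets at the corners of a rectangle in the normal plane. To leading order both side lengths are free, so a sheet can be held at any point of a quadrant. We take many rectangles and join their corners by sparser families of catenoidal necks, along the edges of an arbitrary graph. The crossings of the graph create the knotting.

The analysis uses ideas from linearised doubling [KM], stacking [W], balancing of necks [T, KY], and the electrostatic description of doublings [CS]. The gluing statements we need are proved below.

## 2. Surfaces defined by graphs

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^2$ and $\Omega=\{|x|<\pi/(2\sqrt2),\ |y|<\pi/\sqrt2\}$. Write $z=(s,t)\in\mathbb T$ and $u=(x,y)\in\Omega$. Embed $\mathbb T\times\Omega$ in $S^4\subset\mathbb C^2\times\mathbb R$ by
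$$\Big(\cos\tfrac y{\sqrt2}\cos\big(\tfrac\pi4+\tfrac x{\sqrt2}\big)e^{\mathrm is},\ \cos\tfrac y{\sqrt2}\sin\big(\tfrac\pi4+\tfrac x{\sqrt2}\big)e^{\mathrm it},\ \sin\tfrac y{\sqrt2}\Big).$$
Twice the round metric is
$$\bar g=dy^2+\cos^2\tfrac y{\sqrt2}\,\big[dx^2+(1-\sin\sqrt2x)\,ds^2+(1+\sin\sqrt2x)\,dt^2\big].$$
Translations in $z$ and the reflections $s\mapsto-s$, $t\mapsto-t$ are isometries. The area integrand of a graph $u(z)$ is
$$1+\tfrac12|\nabla u|^2-\tfrac12u\cdot Vu+O(|u|^3+|\nabla u|^3),\qquad V=\operatorname{diag}(2,1).\tag{1}$$
Thus the Jacobi operator of the Clifford torus $\{u=0\}$ is $L=\Delta+V$.

Let $\Gamma$ be a finite graph drawn in $(0,\infty)^2$ with straight edges, which may cross. Denote its vertices by $P_a=(x_a,y_a)$. Call $\Gamma$ *admissible* if:

- it has no isolated vertices;
- the $x_a$ are distinct, the $y_a$ are distinct, and no three vertices are collinear;
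- distinct edges have distinct absolute slopes.

Let $\widehat\Gamma$ consist of the four images of $\Gamma$ under the *mirrors* $(x,y)\mapsto(\pm x,\pm y)$, together with the sides of the rectangles with corners $(\pm x_a,\pm y_a)$. Its edges are *horizontal*, *vertical* or *oblique*.

Scale $\widehat\Gamma$ into $\Omega$ and take the torus $\mathbb T\times\{v\}$ for each vertex $v$. For each edge $e$ choose one or more small discs $B\subset\mathbb T$, so that all the handles $B\times e$ are disjoint. Replace each $B\times\partial e$ by $\partial B\times e$. We say that the result, and any surface isotopic to it, has *type $\Gamma$*.

**Theorem 3.** Let $\Gamma$ be admissible. After an arbitrarily small perturbation of its vertices, there are embedded minimal surfaces $\Sigma_j\subset S^4$ of type $\Gamma$, with bounded area and $\chi(\Sigma_j)\to-\infty$.

### Theorem 3 implies Theorems 1 and 2

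We use the following standard facts; see [B] and [K].

Let a trivial link of spheres bound disjoint co-oriented balls, with meridians $z_a$. The core of a handle from sphere $a$ to sphere $b$ reads a word $w$ as it crosses the balls. Surgery adds a relation
$$z_a=w\,z_b^{\pm1}w^{-1}\tag{2}$$
to the free group on the $z_a$. The group of every closed surface in $S^4$ has a finite presentation of this form.

On an oriented surface, an orientation-compatible handle is determined up to isotopy by the homotopy class of its core, with the ends free to move on the surface. So an oriented ribbon surface is determined by its words. Two moves will be used.

- **(M1)** If a relation (2) has $a\ne b$ and $z_a$ does not occur in $w$, eliminate $z_a$ by substitution. This contracts sphere $a$ along the handle and preserves the isotopy type.
- **(M2)** Delete a relation $z_a=z_a$ with trivial word, or a duplicate of another relation. In the oriented case this removes a trivial handle.

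From each vertex of $\widehat\Gamma$ draw the horizontal ray pointing away from the $y$-axis, co-oriented away from the $x$-axis. Assign a generator to each ray. Each edge reads a word by crossing the rays. It gives the relation (2) expressing that the loop encircling the edge is trivial. Call this presentation $\mathcal P(\widehat\Gamma)$. Define $\mathcal P(\Gamma)$ likewise, using only $\Gamma$.

*A surface of type $\Gamma$ is ribbon, and its presentation reduces to $\mathcal P(\widehat\Gamma)$ by (M2).* The closures in $S^4$ of the sets $\mathbb T\times\text{ray}$ are disjoint solid tori. Cut each along a meridian disc lying over a coordinate circle of $\mathbb T$ that misses all the discs $B$. This gives disjoint balls, which the handles cross just as the edges cross the rays. Undoing each cut attaches one more handle, with trivial word.

*$\mathcal P(\widehat\Gamma)$ reduces to $\mathcal P(\Gamma)$.* Horizontal edges cross no ray, so (M1) identifies each left generator with its mirror image on the right. Let $z_a$ and $z_a'$ be the remaining upper and lower generators. Both vertical edges at $a$ give
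$$z_a'=Wz_aW^{-1},\qquad W=w(z')^{-1}w(z),$$
where $w$ involves only vertices lower than $P_a$. By induction on $y_a$, (M1) replaces $z_a'$ by $z_a$, and (M2) removes the second vertical edge. The four images of each oblique edge now give the same relation, and (M2) removes three of them.

*Every presentation (2) is obtained by (M1) from $\mathcal P(\Gamma)$ for some admissible $\Gamma$.* Add generators $\bar z_a$ and relations $\bar z_a=z_a^{-1}$. Rewrite each relation with sign $+$ as $\bar z_a=wz_b^{-1}w^{-1}$, so that all signs are $-$. Place a vertex in the quadrant for each generator, at distinct heights. Represent each relation by a generic polygonal path, with at least two corners, that reads its word.

Now cut off each corner by a very short segment $cc'$, and make $c,c'$ vertices. The short edge gives $z_{c'}=z_c^{-1}$. Any other edge crosses the two new rays consecutively or not at all, except near an endpoint at $c$ or $c'$, where the extra letter does not affect the relation. So after eliminating $z_{c'}$, the letter $z_c$ occurs in no word. Eliminating these generators successively along each path recovers the original relation. A small perturbation makes the graph admissible without changing any word.

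Since the moves preserve the group, this proves Theorem 1. If all the original signs are $+$, then $\Gamma$ and $\widehat\Gamma$ are bipartite, so surfaces of type $\Gamma$ are orientable. This proves Theorem 2. ∎

The rest of the paper proves Theorem 3.

## 3. A one-dimensional balancing problem

The necks of an edge $e$ will lie near a circle $s=s_e$ and carry a total flux proportional to a vector $f_e\in\mathbb R^2$. We first choose these data.

Put $\ell=\pi/6$. The solution of $g''+Vg=\delta_0I$ on $\mathbb R/2\ell\mathbb Z$ is $g=\operatorname{diag}(g_1,g_2)$, where
$$g_\nu(s)=\frac{\cos(\omega_\nu(\ell-|s|))}{2\omega_\nu\sin(\omega_\nu\ell)}\quad(|s|\le\ell),\qquad\omega_1=\sqrt2,\quad\omega_2=1.$$
Both entries are positive, and $g_1(0)\neq g_2(0)$. Set
$$D(s)=\operatorname{diag}(d_1(s),d_2(s))=\operatorname{diag}(g_1(s),g_2(s-\ell)).$$

From now on, count each oblique edge of $\widehat\Gamma$ twice. Orient each edge from $e^-$ to $e^+$, with horizontal edges pointing right, vertical edges pointing up, and oblique edges oriented compatibly with the mirrors. Put $\vec e=e^+-e^-$. Let $b_e(v)=\pm1$ if $v=e^\pm$ and $b_e(v)=0$ otherwise, and put $\beta_{ee'}=\sum_vb_e(v)b_{e'}(v)$.

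A *configuration* consists of $f_e\in\mathbb R^2$ and $s_e\in\mathbb R/2\ell\mathbb Z$ such that:

- $s_e=0$ on horizontal edges and $s_e=\ell$ on vertical edges;
- the two copies of an oblique edge have equal $f_e$ and opposite $s_e$;
- distinct edges that meet in the plane have distinct $s_e$.

We do not require mirror symmetry. Given weights $w_e>0$, define
$$U_v(s)=\sum_eb_e(v)g(s-s_e)f_e,\qquad E=\tfrac12\sum_{e,e'}\beta_{ee'}f_e\cdot g(s_e-s_{e'})f_{e'}-\tfrac12\sum_ew_e|f_e|^2.$$
The function $E$ is smooth on configurations. Rescaling the $f_e$ on one connected component of $\widehat\Gamma$ takes critical points to critical points.

**Proposition 4.** Let $\sigma_0>0$. After an arbitrarily small perturbation of $\Gamma$, there are weights and a critical point $(f^0,s^0)$ of $E$ such that:

(a) all $f_e^0\neq0$, and $|D(s)^{-1}U_v(s)-v|<\sigma_0$ for all $s$ and $v$;

(b) the kernel of the Hessian consists only of the componentwise rescalings;

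(c) $w_e$ and $|f_e^0|$ agree on copies and mirror images of an edge, and the numbers $1/w_e$, one from each such class, are linearly independent over $\mathbb Q$.

*Proof.* **Step 1: critical points.** Since $\sqrt2\ell<\pi/4$, the functions $d_1^2$ and $d_2^2$ have negative second derivative on $[0,\ell]$. The first increases to a critical point at $\ell$, and the second decreases from a critical point at $0$. So for oblique $e$, the function $|D(s)\vec e|^2$ has a unique critical point in $(0,\ell)$, a nondegenerate maximum. This point determines the absolute slope of $e$. Distinct edges of $\Gamma$ therefore give distinct points.

We seek mirror-symmetric critical points of $E$. On rectangle $a$, put $f_e=(x_a,0)$ on the horizontal sides and $f_e=(0,y_a)$ on the vertical sides. For $e\in\Gamma$ and its images, write $w_e=1/\eta_e$ and $f_e=\eta_eq_e$. Then
$$U_v(s)=D(s)v+O(\max|\eta_e|).$$
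After the $s_e$-equation is divided by $\eta_e$, the oblique equations extend analytically to $(\eta_e)=0$. There they read
$$q_e=D(s_e)\vec e,\qquad q_e\cdot D'(s_e)\vec e=0.$$
By the first paragraph and the implicit function theorem, they have a solution analytic in the $P_a$ and the small parameters $\eta_e$. By symmetry, the remaining equations hold if the horizontal and vertical weights are
$$w_a=2U_{P_a,1}(0)/x_a,\qquad w_a'=2U_{P_a,2}(\ell)/y_a.\tag{3}$$
At $(\eta_e)=0$ these equal $2g_1(0)$ and $2g_2(0)$. For small positive $\eta_e$ we obtain critical configurations satisfying (a).

**Step 2: the Hessian.** Write $\eta_e=\eta\bar\eta_e$ with $\bar\eta_e\in[1,2]$. Freeze the weights (3). In terms of the rectangle fluxes and the variables $(q_e,s_e)$,
$$E=Q+\eta\Psi+O(\eta^2)\quad\text{in }C^2,$$
where $Q$ is a sum of quadratic forms, one for each rectangle and each coordinate of $\mathbb R^2$.

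Let $A_\pm$ and $B_\pm$ be the first coordinates of the fluxes on the horizontal and vertical sides of one rectangle. Their contribution to $Q$ is
$$(g_1(0)-g_2(0))(B_+^2+B_-^2)+g_1(\ell)(A_+-A_-)(B_+-B_-).$$
Its kernel is $\{A_+=A_-,\ B_\pm=0\}$. The second coordinate is analogous. Hence $\ker Q$ consists exactly of the rectangle fluxes of Step 1, with arbitrary $(x_a,y_a)$.

Take the Schur complement of the nondegenerate part of $Q$. For small $\eta$, it shows that the nullity of $E$ is at most that of $\Psi$ restricted to $\ker Q\times\{(q,s)\}$, at the limiting critical point. For suitable constants $c_a,c_a'$, this restriction is
$$-\sum_a(c_ax_a^2+c_a'y_a^2)+\sum_{e\text{ oblique}}\bar\eta_e\big(q_e\cdot D(s_e)\vec e-\tfrac12|q_e|^2\big).$$
The variables $(q_e,s_e)$ sit at nondegenerate maxima. Eliminating them leaves
$$-\sum_a(c_ax_a^2+c_a'y_a^2)+4\sum_{e=ab\in\Gamma}\bar\eta_e\max_s\big[d_1(s)^2(x_a-x_b)^2+d_2(s)^2(y_a-y_b)^2\big].$$

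At a critical point we may compute the nullity in the coordinates $X_a=x_a^2$, $Y_a=y_a^2$. The first sum is then linear, and $(\sqrt{X_a}-\sqrt{X_b})^2$ is convex. The Hessian of each maximum is the sum of two nonnegative forms: the Hessian at fixed $s$, and a positive multiple of the square of the variation of the maximising $s$.

The first form vanishes only if $\delta x_a/x_a=\delta x_b/x_b$ and $\delta y_a/y_a=\delta y_b/y_b$. The second vanishes only if the slope of $e$ is stationary, which forces these two ratios to agree. So the kernel consists of one rescaling for each component of $\Gamma$. This proves (b) for small $\eta$, uniformly in $\bar\eta_e$ and locally uniformly in the vertices.

**Step 3: independence.** We claim that $\eta_e$, $1/w_a$ and $1/w_a'$ are linearly independent as analytic functions of the vertices and the $\eta_e$. Suppose
$$\sum k_e\eta_e+\sum(k_a/w_a+k_a'/w_a')\equiv0.$$
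By (3), at $(\eta_e)=0$ we have
$$\partial_{\eta_e}w_a=4b_e(P_a)\,d_1(s_e)^2\,\vec e_1/x_a,\qquad\partial_{\eta_e}w_a'=4b_e(P_a)\,d_2(s_e)^2\,\vec e_2/y_a.$$
For $e=ab$ it follows that
$$k_e=\alpha_e\,(k_a/x_a-k_b/x_b)+\alpha_e'\,(k_a'/y_a-k_b'/y_b),$$
where $\alpha_e,\alpha_e'\ne0$ depend only on $\vec e$. Translating $\Gamma$ horizontally shows that $k_a/(x_a+c)-k_b/(x_b+c)$ is independent of $c$. Since $x_a\ne x_b$, we get $k_a=k_b=0$. Similarly $k_a'=k_b'=0$, and then $k_e=0$. Every vertex lies on an edge, so the claim holds.

Each nontrivial rational relation therefore holds only on a null set of parameters. Choose parameters outside these countably many sets and inside the open set where (a) and (b) hold. ∎

Fix such a configuration, with $\sigma_0$ much smaller than the least distance between disjoint members (vertices or edges) of $\widehat\Gamma$.

## 4. Balancing the individual necks

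Let $J\geq2$ be an integer, to be fixed large. We work over the quotient
$$T=(\mathbb R/2\ell\mathbb Z)\times(\mathbb R/\tfrac{2\pi}J\mathbb Z)$$
of $\mathbb T$, on which $L$ is invertible. Let $LK=(2\pi/J)\delta_0I$. For $|s|\le\ell$,
$$K=g(s)-\sum_{j\ge1}\frac{\cosh(\Lambda_j(\ell-|s|))}{\Lambda_j\sinh(\Lambda_j\ell)}\cos jJt,\qquad\Lambda_j=(j^2J^2-V)^{1/2}.\tag{4}$$
Near $0$, the function $K-J^{-1}\log|z|$ is $C^1$ and even. Call its value at the origin $K_0$.

Put $k(t)=K(0,t)$ and $S=|\sin(Jt/2)|$. At $s=0$ the coefficient in (4) is $(jJ)^{-1}+\frac12V(jJ)^{-3}+O((jJ)^{-5})$. Hence
$$k=g(0)+J^{-1}\log(2S)+k_1,$$
where $k_1$ has mean zero and Fourier coefficients $O((jJ)^{-3})$, and $|k_1''|\le C(1+|\log S|)$. With $C$ independent of $J$, this gives
$$|k-g(0)|\le\frac CJ(1+|\log S|),\qquad|k'|\le\frac CS,\qquad\Big|k''+\frac J{4S^2}\Big|\le\frac C{S^2}.\tag{5}$$

By Proposition 4(c) and Kronecker's theorem, there are a sequence $h\to\infty$ and integers $n_e=n_e(h)$, equal on copies of an edge, with
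$$N_e:=Jn_e=\frac2{w_e}\big(h-\log|f_e^0|\big)+o(1).\tag{6}$$
We consider only large $h$ in this sequence. We write **$A\lesssim B$ if $A\le h^CB$** with $C$ independent of $h$.

Give each edge $e$ a *ring* of $n_e$ necks. A neck $i$ has a position $p_i\in T$ and a vector $f_i\in\mathbb R^2$. It inherits $n_i$, $N_i$, $b_i$, $\beta_{ij}$ and its ends $i^\pm$ from its edge. Write $Y=(f_i,p_i)_i$.

Each configuration of Section 3 defines a *ring configuration*, in which $f_i=f_e$ and the $p_i$ are the points $(s_e,2\pi j/N_e)$, $j\in\mathbb Z/n_e$. The reflections $s\mapsto-s$ and $t\mapsto-t$ permute these necks. We restrict throughout to those $Y$ that are symmetric under both reflections, with these permutations. Define
$$\mathcal E(Y)=\frac12\sum_{i\ne j}\frac{\beta_{ij}}{n_in_j}f_i\cdot K(p_i-p_j)f_j+\sum_i\frac1{n_i^2}\Big[f_i\cdot K_0f_i-\frac{|f_i|^2}J\Big(h+\log\frac{N_i}{|f_i|}+\frac12\Big)\Big],$$
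where terms with $\beta_{ij}=0$ are omitted.

**Proposition 5.** If $J$ is large enough, there are ring configurations $Y_*$, whose data converge to $(f^0,s^0)$, such that for some $c>0$
$$|\mathcal E'(Y_*)|\le e^{-ch},\qquad\|\mathcal E''(Y_*)^{-1}\|\lesssim1.$$
Moreover, $\|\mathcal E'''(Y)\|\lesssim1$ for $|Y-Y_*|_\infty\le h^{-2}$.

*Proof.* The last assertion holds because interacting necks are at distance at least $c/h$.

**Ring directions.** By (4), for $s$ bounded away from $2\ell\mathbb Z$, the average of $K-g$ over a ring is $O(e^{-ch})$, and so are its derivatives. Within a ring we use $\prod_{j=1}^{n-1}2\sin(\pi j/n)=n$. On ring configurations this gives
$$\mathcal E=\tfrac12\sum\beta_{ee'}f_e\cdot g(s_e-s_{e'})f_{e'}-\sum N_e^{-1}|f_e|^2\big(h-\log|f_e|+\tfrac12\big)+O(h^{-3}).$$
By (6), in $C^2$ near $(f^0,s^0)$,
$$\mathcal E=E+h^{-1}E_1+o(h^{-1}),\qquad E_1=\tfrac12\sum w_e|f_e|^2\Big(\log\frac{|f_e|}{|f_e^0|}-\frac12\Big).$$

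Let $Z$ be the manifold of rescalings of $(f^0,s^0)$. On $Z$, the function $E_1$ is a positive combination of the functions $\lambda^2(\log\lambda-\frac12)$ of the scale factors. It has a nondegenerate critical point where all the factors equal $1$.

Take coordinates $(a,b)$ with $Z=\{b=0\}$, and substitute $b=b'/h$. As a function of $(a,b')$, the map $h(\partial_a\mathcal E,\partial_b\mathcal E)$ converges locally in $C^1$ to
$$\big(\partial_aE_1(a,0),\ \partial_b^2E(a,0)\,b'+\partial_bE_1(a,0)\big).$$
By Proposition 4(b), this limit has a nondegenerate zero. So the restriction of $\mathcal E$ to ring configurations has a critical point $Y_*$ with the stated limit, and its inverse Hessian is $O(h)$.

**Decoupling.** Write variations as $\delta f_i=\varphi_i$ and $\delta p_i=(\sigma_i,\vartheta_i)$, and use the norm $\|a\|^2=\sum|a_i|^2/n_i$. By symmetry, $\vartheta$ has mean zero on each ring. So the orthogonal complement of the ring directions consists of the variations with mean zero on each ring.

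If we replace $K$ by $g$ in all terms coupling different rings, then $\mathcal E$ becomes invariant under $t$-translations and relabellings of each ring separately. Its gradient at a ring configuration is then a ring direction. The replacement changes this gradient, and its derivatives in ring directions, by $O(e^{-ch})$. Thus $\mathcal E'(Y_*)$ and the mixed block of $\mathcal E''(Y_*)$ are exponentially small.

**Mean-zero directions.** Put $S_{ij}=|\sin(J(t_i-t_j)/2)|$ and
$$\mathcal D_e(a)=n_e^{-2}\sum_{i\ne j\in e}\frac{(a_i-a_j)^2}{S_{ij}^2}.$$
If $a$ has mean zero on the ring $e$, then $\mathcal D_e(a)\ge2\|a\|_e^2$. Define a norm by
$$\mathcal N^2=\|\varphi\|^2+J\sum_e\big(\mathcal D_e(\sigma)+\mathcal D_e(\vartheta)\big).$$
We claim that, with constants independent of $J$,
$$\mathcal E''=\sum_e\Big[-w_e\|\varphi\|_e^2+\frac{J|f_e|^2}4\big(\mathcal D_e(\sigma)-\mathcal D_e(\vartheta)\big)\Big]+\big(O(J^{-1/2})+o(1)\big)\mathcal N^2.\tag{7}$$

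By (6), the single-neck terms contribute $-(w_e+o(1))\|\varphi\|_e^2$.

Between different rings, $K$ is bounded in $C^2$ and $K-g=O(1/J)$. The part of the $\varphi\varphi$ term involving $g$ vanishes because $\varphi$ has mean zero. So these interactions belong to the error term.

On $\{s=0,\ t\neq0\}$ we have $K_s=K_{st}=0$ and $K_{ss}=-k''-Vk$. The pairs within one ring therefore contribute
$$n_e^{-2}\sum_{i\ne j}\Big[2\varphi_i\cdot k\varphi_j+2(\vartheta_i-\vartheta_j)(\varphi_i+\varphi_j)\cdot k'f_e+(\vartheta_i-\vartheta_j)^2f_e\cdot k''f_e-(\sigma_i-\sigma_j)^2f_e\cdot(k''+Vk)f_e\Big],$$
with kernels evaluated at $t_i-t_j$. We apply (5). The first term is $O(J^{-1}+n_e^{-1})\|\varphi\|^2$, since $\varphi$ has mean zero and the ring averages of $|\log S_{ij}|$ are bounded. The second is $O(\|\varphi\|\mathcal D_e(\vartheta)^{1/2})$ by Cauchy–Schwarz. The last two give the main terms of (7), up to $O(\mathcal D_e(\sigma)+\mathcal D_e(\vartheta))$. This proves (7).

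The main form in (7) is a direct sum of forms in $\varphi$, $\sigma$ and $\vartheta$, each uniformly definite with respect to $\mathcal N$. Fix $J$ large. Then the mean-zero block has bounded inverse for all large $h$, and the proposition follows. ∎

## 5. Gluing

Put
$$\varepsilon=2e^{-h},\qquad\delta=h^{-3},\qquad\tau_i=\varepsilon f_i/N_i\in\mathbb R^2.$$
Our parameters are $Y$, with $|Y-Y_*|_\infty\le h^{-2}$, and a symmetric family of vectors $\kappa_i\in\mathbb R^2$ with $|\kappa_i|\le\varepsilon$. All estimates are uniform in the parameters. Note that $|\tau_i|$ is comparable to $\varepsilon/h$, and that positive powers of $\varepsilon$ absorb the losses in $\lesssim$.

### 5.1 The approximate surface

Set
$$u_v=\varepsilon\sum_i n_i^{-1}b_i(v)K(\cdot-p_i)f_i.$$
Near $p_i$ write $r=|z-p_i|$. The regular parts $\hat u_i^\pm=u_{i^\pm}\mp\tau_i\log r$ are $C^1$ there. Define the centres and mismatches
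$$c_i=\tfrac12(\hat u_i^++\hat u_i^-)(p_i)-\kappa_i,\qquad m_i^\pm=\hat u_i^\pm(p_i)-c_i\mp\tau_i\log(2/|\tau_i|).$$
Direct differentiation of $\mathcal E$ gives
$$m_i^++m_i^-=2\kappa_i,\qquad m_i^+-m_i^-=\varepsilon n_i\,\partial_{f_i}\mathcal E,\qquad\tau_i\cdot\nabla(\hat u_i^+-\hat u_i^-)(p_i)=\frac{\varepsilon^2}J\partial_{p_i}\mathcal E.\tag{8}$$

Fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. With $p_i=(s_i,t_i)$, let
$$\zeta_i=\chi(r/\delta)\cos\big(\sqrt V(s-s_i)\big),\qquad\tilde u_v=u_v-\sum_{i^\pm=v}\zeta_im_i^\pm.$$
Then $\zeta_i(p_i)=I$, $\nabla\zeta_i(p_i)=0$, and $L\zeta_i$ is supported in $\{\delta\le r\le2\delta\}$. For $r\le\delta$ and each fixed $j\ge0$,
$$r^j\Big|\nabla^j\Big(\tilde u_{i^\pm}-c_i\mp\tau_i\log\frac{2r}{|\tau_i|}\Big)\Big|\lesssim\varepsilon r.\tag{9}$$

Define an immersed closed surface $X:M\to T\times\Omega$ as follows. Start with the graphs of the $\tilde u_v$, which we call *sheets*. Over $\{r\le\varepsilon^{1/2}\}$, replace the sheets $i^\pm$ by the catenoid
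$$(\xi,\theta)\mapsto\big(p_i+|\tau_i|\cosh\xi\,(\cos\theta,\sin\theta),\ c_i+\xi\tau_i\big).$$
Its two halves are the graphs of $c_i\pm\tau_i\operatorname{arcosh}(r/|\tau_i|)$. Interpolate between these and $\tilde u_{i^\pm}$ using $\chi(r/\varepsilon^{1/2})$.

We use the flat product metric on $T\times\mathbb R^2$ for norms, for the area element $dA$ of $M$, and for the normal projection $\perp$. For a small normal field $\phi$, define $\mathcal H$ by requiring that the first variation of $\bar g$-area at $X+\phi$, in any direction $\dot X$, be $-\int\langle\mathcal H,\dot X\rangle\,dA$. Put $\mathcal F(\phi)=\mathcal H^\perp$. Since $\mathcal H$ is orthogonal to the tangent planes of $X+\phi$, this immersion is minimal exactly when $\mathcal F(\phi)=0$.

Let $\rho=r$ on the annulus $\{r\le\delta\}\subset M$ around each neck, and $\rho=\delta$ elsewhere. Rescaled by $\rho^{-1}$, balls of radius $\rho/10$ in $M$ have uniformly bounded geometry. Let $\|\phi\|_{k,\gamma}$ be the supremum, over these balls, of $\rho^{-\gamma}$ times the rescaled $C^{k,1/2}$ norm of $\phi$.

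For vectors $\mu_i^\pm$ in the $u$-plane and $\lambda_i$ in the $z$-plane, put
$$\mathcal S(\mu,\lambda)=\sum_{i,\pm}\big((L\zeta_i)\mu_i^\pm\big)^\perp+\sum_i\chi(|\xi|)\lambda_i^\perp.$$
The terms are supported on sheet $i^\pm$ and on neck $i$, respectively. We claim that
$$\|\mathcal F(0)+\mathcal S(m,0)\|_{0,-3/2}\lesssim\varepsilon^{5/4}.\tag{10}$$

Where $\rho\ge\varepsilon^{1/2}$, the nonlinear terms coming from (1) are $\lesssim\varepsilon^2\rho^{-3}$. By (9), the interpolation contributes $\lesssim(\varepsilon r+\varepsilon^3r^{-2})r^{-2}$ at $r\sim\varepsilon^{1/2}$.

On the catenoids the Euclidean mean curvature vanishes. The change of metric contributes $\lesssim\varepsilon\cdot\varepsilon r^{-2}$ through the second fundamental form. The Christoffel term is a smooth function of $u$ and the tangent plane. It vanishes for the $z$-plane at $u=0$, because the Clifford torus is minimal, so it is $\lesssim\varepsilon/r$.

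The same bounds hold for rescaled derivatives. Multiplying by $\rho^{3/2}$ gives (10).

### 5.2 The linear problem

**Lemma 6.** There is a linear map $W\mapsto(\phi,\mu,\lambda)$ such that
$$D\mathcal F(0)\phi=W+\mathcal S(\mu,\lambda),\qquad\|\phi\|_{2,1/2}+|\mu|\lesssim\|W\|_{0,-3/2}.$$

*Proof.* We first solve two model problems. Each solution operator is independent of $\gamma\in(0,1)$.

*Sheets.* Let $W_v$ be a source on a punctured sheet, with $\|W_v\|_{0,\gamma-2}\le1$. The Green function has a logarithmic singularity, and its convolution with a function bounded by $r^{\gamma-2}$ is $C^{0,\gamma}$. So $\psi=L^{-1}W_v$ has $C^{0,\gamma}$ norm $\lesssim1$. Put $\phi_v=\psi-\sum\zeta_i\psi(p_i)$, summing over the necks on this sheet. Then $|\phi_v|\lesssim\rho^\gamma$, and Schauder estimates give
$$L\phi_v=W_v-\sum(L\zeta_i)\psi(p_i),\qquad\|\phi_v\|_{2,\gamma}\lesssim1.$$

*Necks.* On the complete unit catenoid in $\mathbb R^3\subset\mathbb R^4$, the Jacobi operator is
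$$\mathcal J=\cosh^{-2}\xi\ \operatorname{diag}\big(\partial_\xi^2+\partial_\theta^2+2\operatorname{sech}^2\xi,\ \partial_\xi^2+\partial_\theta^2\big).$$
We solve $\mathcal J\phi=W+\chi(|\xi|)\lambda^\perp$ with $\|\phi\|_{2,\gamma}\le C\|W\|_{0,\gamma-2}$, where now $\rho=\cosh\xi$.

For the $\theta$-independent part, integrate from $\xi=0$ with zero Cauchy data. The homogeneous solutions are $\tanh\xi$ and $1-\xi\tanh\xi$ in the first component, and $1$ and $\xi$ in the second. The integral kernels are therefore $O(1+|\xi-\xi'|)$, which gives the estimate because $\gamma>0$.

On functions of zero $\theta$-mean, the indicial roots of $\cosh^2\xi\,\mathcal J$ are the nonzero integers. For the weight $e^{\gamma|\xi|}$ with $|\gamma|<1$, this operator is thus Fredholm, with kernel and cokernel equal to its $L^2$ kernel [LM]. The only negative eigenvalue of $-\partial_\xi^2-2\operatorname{sech}^2\xi$ is $-1$. So this kernel is spanned by $\operatorname{sech}\xi\cos\theta$ and $\operatorname{sech}\xi\sin\theta$ in the first component. These are precisely the fields $\lambda^\perp$. Choose $\lambda$ to satisfy the solvability condition, and take $\phi$ orthogonal to the kernel. The estimate is scale invariant, so it holds for every waist radius.

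*Patching.* Let $\|W\|_{0,-3/2}=1$. Split $W$ using the cutoffs $\chi(r/\varepsilon^{3/4})$. Solve for the inner parts on the catenoids. Solve for the outer parts on the sheets, identifying normal vectors with $u$-vectors by $\perp$. Multiply the neck solutions by $\chi(4r/\varepsilon^{1/2})$ and the sheet solutions by $1-\chi(\rho/\varepsilon^{7/8})$, and add. Taking $\gamma=1/2$ shows that the sum satisfies the required bound.

It remains to estimate the error in $\|\cdot\|_{0,-3/2}$. On the support of a neck solution, the rescaled ambient metric is within $\lesssim\rho\le\varepsilon^{1/2}$ of the flat one. On the support of a sheet solution, the rescaled surface is within $\lesssim\varepsilon/\rho\le\varepsilon^{1/8}$ of $T\times\{0\}$. So replacing $D\mathcal F(0)$ by the model operators costs $\lesssim\varepsilon^{1/8}$.

For the neck cutoff use $\gamma=1/4$. The source has norm $\lesssim\varepsilon^{3/16}$ in that weight, so the commutator costs $\lesssim\varepsilon^{3/16-1/8}=\varepsilon^{1/16}$. For the sheet cutoff use $\gamma=3/4$. The source has norm $\lesssim\varepsilon^{-3/16}$, so the commutator costs $\lesssim\varepsilon^{7/32-3/16}=\varepsilon^{1/32}$.

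The total error tends to zero, and a Neumann series completes the proof. ∎

### 5.3 The nonlinear problem

Put $\mathcal Q(\phi)=\mathcal F(\phi)-\mathcal F(0)-D\mathcal F(0)\phi$. In the rescaled charts, $\rho\mathcal F$ is a uniformly smooth function of the 2-jet of $\phi/\rho$. Since $1/\rho\lesssim1/\varepsilon$, on the ball $\|\phi\|_{2,1/2}\le\varepsilon$ we have
$$\|\mathcal Q(\phi)-\mathcal Q(\phi')\|_{0,-3/2}\lesssim\varepsilon^{-1/2}\big(\|\phi\|_{2,1/2}+\|\phi'\|_{2,1/2}\big)\|\phi-\phi'\|_{2,1/2}.$$
Apply Lemma 6 to $W=-\mathcal F(0)-\mathcal S(m,0)-\mathcal Q(\phi)$. By (10), this defines a contraction of the ball. Its fixed point satisfies
$$\mathcal F(\phi)=\mathcal S(\mu-m,\lambda),\qquad\|\phi\|_{2,1/2}+|\mu|\lesssim\varepsilon^{5/4}.\tag{11}$$

Every step commutes with the two reflections. For fixed $h$, the vectors $\mu$ and the field $\phi\in C^2$ depend continuously on $(Y,\kappa)$, after smoothly identifying the surfaces $M$. Indeed, the model solution operators take Hölder-bounded, uniformly convergent sources to $C^2$-convergent solutions. The Neumann series and the contraction iteration both converge uniformly in the parameters.

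### 5.4 Removing the obstructions

Let $a$ be a constant vector in the $z$-plane, so that $a$ is a Killing field of $\bar g$. Let $\Phi_i\cdot a$ be its conormal flux through the two boundary circles of the annulus $\{r\le\delta/2\}$ of $X+\phi$ at neck $i$. By the first variation formula, $\Phi_i\cdot a=\int\langle\mathcal H,a\rangle\,dA$ over this annulus.

There, (11) gives $\mathcal H=\chi(|\xi|)(\lambda_i^\perp+o(|\lambda_i|))$. Hence $\Phi_i\cdot\lambda_i\ge c|\tau_i|^2|\lambda_i|^2$, and **$\Phi_i=0$ implies $\lambda_i=0$**.

Near each boundary circle, $X+\phi$ is a graph within $\lesssim\varepsilon^{5/4}$ of $\tilde u=\tilde u_{i^\pm}$ in $C^1$. Let $\mathbf n$ be the radial unit vector in the $z$-plane. By (1), the flux through this circle is
$$\oint\Big[\tfrac12\big(|\nabla\tilde u|^2-\tilde u\cdot V\tilde u\big)\,a\cdot\mathbf n-\partial_a\tilde u\cdot\partial_{\mathbf n}\tilde u\Big],$$
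up to an error $\lesssim\varepsilon^{9/4}|a|$. Since $L\tilde u=0$ for $0<r<\delta$, the integral is independent of the radius. Letting $r\to0$ gives $\mp2\pi\,\tau_i\cdot\partial_a\hat u_i^\pm(p_i)$. By (8),
$$\Big|\Phi_i+\frac{2\pi\varepsilon^2}J\partial_{p_i}\mathcal E\Big|\lesssim\varepsilon^{9/4}.$$

Together with (8) and (11), this shows that the equations $m=\mu$ and $\Phi=0$ take the form
$$\kappa=\tfrac12(\mu^++\mu^-),\qquad\mathcal E'(Y)=\mathcal R(Y,\kappa),$$
where $\mathcal R$ is continuous and symmetric, and $|\mathcal R|\lesssim\varepsilon^{1/4}$. Consider the map
$$(Y,\kappa)\mapsto\Big(Y-\mathcal E''(Y_*)^{-1}\big(\mathcal E'(Y)-\mathcal R\big),\ \tfrac12(\mu^++\mu^-)\Big).$$
If $|Y-Y_*|_\infty\le R\le h^{-2}$, then by Proposition 5 the first component is within $\lesssim e^{-ch}+R^2+\varepsilon^{1/4}$ of $Y_*$. The second component is $\lesssim\varepsilon^{5/4}$.

Take $R=h^{-C_0}$ with $C_0$ large and fixed. Then the map preserves the compact convex set $\{|Y-Y_*|_\infty\le R,\ |\kappa_i|\le\varepsilon\}$, and Brouwer's theorem gives a fixed point. At that point $m=\mu$ and $\lambda=0$. So $X+\phi$ is minimal, and its image is smooth by elliptic regularity.

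## 6. Embeddedness and isotopy type

By (4), the average of $K$ over a ring at $s=0$, with spacing $2\pi/N$, is
$$g(s)+N^{-1}\log\big|1-e^{-N(|s|+\mathrm it)}\big|+O(N^{-2})\qquad(|s|\le\ell).$$
At distance at least $\delta/2$ from the points of the ring, this equals $g(s)+O(h^{-1}\log h)$. For $C_0$ large, passing from $Y_*$ to $Y$ changes the corresponding sums by $o(1)$. Also $|m|=|\mu|\lesssim\varepsilon^{5/4}$. So outside the $\delta$-discs of its own necks, sheet $v$ satisfies
$$\tilde u_v=\varepsilon\big(U_v(s)+o(1)\big).\tag{12}$$

Inside these discs, $|\nabla\hat u_i^\pm|\le Ch\varepsilon$. Indeed, there are $O(h)$ other necks on the sheet, each of size $O(\varepsilon/h)$ and at distance at least $c/h$. Since $h\varepsilon\delta=o(|\tau_i|)$, the two halves of neck $i$ are the graphs of
$$c_i\pm\tau_i\operatorname{arcosh}(r/|\tau_i|)+o(|\tau_i|),\qquad|\tau_i|\le r\le\delta,\tag{13}$$
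with no error term for $r\le\varepsilon^{1/2}$. Each neck is therefore embedded, and lies within $o(\varepsilon)$ of the segment joining its two sheets.

Now apply the fibrewise map $u\mapsto\varepsilon^{-1}D(s)^{-1}u$, with $D$ slightly smoothed. It is positive and diagonal, so it does not affect the isotopy type. By (12), (13) and Proposition 4(a), sheet $v$ then lies within $2\sigma_0$ of $T\times\{v\}$ away from its necks. Neck $i$ lies within $2\sigma_0$ of its edge $e$, over the disc $B_\delta(p_i)$.

No edge contains a vertex other than its ends, and necks whose edges meet lie over disjoint discs. By the choice of $\sigma_0$, the surface $M$ is embedded.

Interpolate linearly in the fibres between this surface and the constant sheets $T\times\{v\}$ joined by rotationally symmetric tubes along the edges. The separation just described persists. Within each neck, the difference between the two halves keeps a positive inner product with $\vec e$. The interpolation is thus an isotopy, and the lift of $M$ to $\mathbb T\times\Omega$ has type $\Gamma$.

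Return to the original scale and put $\tau_*=\min|\tau_i|$. For a small fixed $c>0$, intrinsic balls of radius $2c\tau_*$ in $M$ are graphs of small slope over their tangent planes. By (12) and (13), points at intrinsic distance at least $c\tau_*$ are at ambient distance at least $c'\tau_*$, for a fixed $c'>0$. By (11), $|\phi|=o(\tau_*)$ and $|\nabla\phi|=o(1)$. Hence $X+t\phi$ is an embedding for every $t\in[0,1]$.

The lift of $X+\phi$ is therefore a closed embedded minimal surface of type $\Gamma$ in $S^4$. Its number of necks is comparable to $h$, so its Euler characteristic tends to $-\infty$. The necks have total area tending to zero, and the sheets have slopes tending to zero away from them. So the area in the unit sphere tends to $8\pi^2$ times the number of vertices of $\Gamma$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
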